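\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\sm}[1]{\begin{smallmatrix}#1\end{smallmatrix}}
\numberwithin{equation}{section}

\title{Wieland gyration, link patterns and descending plane partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define the link pattern of a descending plane partition (DPP) and prove that the number of DPPs with link pattern $\pi$ is the number $A_\pi$ of fully packed loop configurations (FPLs) with link pattern $\pi$. The Razumov--Stroganov correspondence therefore holds for DPPs. The proof is an explicit bijection from FPLs to DPPs that preserves the link pattern. It involves no signs and consists of $O(n^3)$ moves of a generalized Wieland gyration. Its main part is a bijection from alternating sign matrices to DPPs which also turns the position of the $1$ in the top row into the number of parts equal to $n$.
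\end{abstract}

\maketitle

\section*{Introduction}

Fully packed loop configurations (FPLs) of size $n$ encode $n\times n$ alternating sign matrices (ASMs). As conjectured in~\cite{MRR}, there are as many of them as there are descending plane partitions (DPPs) of order $n$; see~\cite{Andrews,Zeilberger}. An FPL has a \emph{link pattern}, which records how its paths connect the boundary. The numbers $A_\pi$ of FPLs with link pattern $\pi$ are invariant under rotation of $\pi$ by a theorem of Wieland~\cite{Wieland}. They form the ground state of the $O(1)$ loop model, as predicted by Razumov and Stroganov~\cite{RS} and proved by Cantini and Sportiello~\cite{CS}. For special $\pi$, such as three bundles of nested arches, $A_\pi$ counts plane partitions in a region that depends on $\pi$~\cite{DZZ}. To our knowledge, however, no counterpart of the link pattern on DPPs has been found.

Beil, Fischer and Nadeau~\cite{BFN} adapted Wieland's gyration to FPLs in a triangle and showed that iterating it removes all edges of a certain kind, the drifters. They proposed to count the resulting stable configurations first, and to reach the others by gyration. Forbidding drifters deletes every second vertical edge of the grid. What remains is the honeycomb lattice, where fully packed loops are the complements of perfect matchings. The iteration in~\cite{BFN} is many-to-one, and one may ask whether the FPLs of the whole square can be moved to the honeycomb lattice reversibly.
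\medskip

The main result of this article is that they can. The target is a piece of the honeycomb lattice wrapped into a cone, whose perfect matchings are the DPPs. The complement of such a matching gives each DPP $D$ a link pattern $\pi(D)$, and Theorem~\ref{Thm:FPL} is a bijective proof of
\[
A_\pi=\#\{D \text{ a DPP of order } n:\ \pi(D)=\pi\}\qquad\text{for every link pattern }\pi .
\]
The central step, Theorem~\ref{Thm:Main}, is a bijection from ASMs to DPPs. It uses no involution principle, runs in polynomial time, and sends the matrices whose top $1$ is in column $i$ to the DPPs with $i-1$ parts equal to $n$.

Earlier refinements of the ASM--DPP relation concern the statistics of~\cite{MRR}, whose joint distribution was determined in~\cite{BDZ}. Using signed sets, Fischer and Konvalinka~\cite{FK} constructed bijections $\mathrm{DPP}_{n-1}\times\mathrm{ASM}_{n,i}\to\mathrm{ASM}_{n-1}\times\mathrm{DPP}_{n,i}$, where the index $i$ has the meaning above. A recent preprint of Schlosser~\cite{Schlosser} announces a bijection by local rules that respects the statistics studied by Behrend, Di Francesco and Zinn-Justin. The link pattern is not among these statistics, and we do not use either construction.

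We do use several known ideas. Our gyration acts on edge labellings that carry both a system of curves and a web in the sense of Kuperberg~\cite{Kuperberg}. Its rule for an interior cell is a case of the square switch for webs~\cite{CKM}, which is urban renewal for superposed dimer configurations~\cite{FLL}; square moves on webs are related to ASMs in~\cite{GPPSS}. The square switch sometimes turns one web into two. We make it bijective by matching vertices of the web with faces, as in Tutte's theory of trinities~\cite{Tutte}. The new point is that there are two such gyrations, and that one followed by the inverse of the other converts one layer of square lattice into honeycomb lattice.
\medskip

Section~\ref{Sec:Def} places ASMs and DPPs on a common graph, defines their link patterns, and introduces marked webs. Section~\ref{Sec:Gyr} defines the gyration and shows that it is bijective (Theorem~\ref{Thm:Gyr}). Theorems~\ref{Thm:Main} and~\ref{Thm:FPL} are stated at the end of that section and proved in Section~\ref{Sec:Proof}. Section~\ref{Sec:App} gives applications.

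\section{Definitions and elementary properties}\label{Sec:Def}

\subsection{Fully packed loop configurations}

Let $G_n$ be the square grid with vertices $(x,y)$, $0\le x,y\le n-1$, together with its $4n$ external edges, which we call \emph{legs}. The cells of such a grid are \emph{interior cells} (four edges), \emph{side cells} (two legs and one further edge) and \emph{corner cells} (two legs).

An \emph{FPL} of size $n$ is a colouring of the edges of $G_n$ in black and white with two white edges at every vertex, in which the legs alternate in colour and the topmost left leg is white. Number the white legs clockwise from $1$ to $2n$. The white paths pair them without crossings, and this pairing is the \emph{link pattern}. Wieland gyration~\cite{Wieland} gives a permutation of the FPLs that rotates the link pattern by one step. So the choice of the first leg does not affect $A_\pi$.

\subsection{Cone configurations}

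Direct all edges of $G_n$ to the right or downwards. For $1\le i\le n-1$, join the bottom leg at $(i,0)$ to the left leg at $(0,i-1)$, so that they form a single edge, called \emph{arc $i$}. The arcs are drawn without crossings around the lower left corner. The left leg at $(0,n-1)$ and the bottom leg at $(0,0)$ remain free.

\begin{Def}
A \emph{cone configuration} of size $n$ is a colouring of this graph in black and white such that
\begin{enumerate}
\item[(i)] the top and right legs are white, and the two other free legs are black;
\item[(ii)] every vertex has as many incoming as outgoing black edges.
\end{enumerate}
A vertex with four black edges is a \emph{contact}.
\end{Def}

At a vertex with two white edges, join them. At a vertex with four white edges, \emph{join the two incoming edges, and join the two outgoing edges}. This produces disjoint curves. They pair the $2n$ white legs, which we number clockwise from the leftmost top leg. This pairing is the \emph{link pattern} $\pi$ of the configuration. Closed curves are ignored.

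An \emph{ASM} is a square matrix with entries $0,\pm1$ whose nonzero entries alternate and sum to $1$ in each row and column. Write its entries on the vertices of $G_n$. Colour a horizontal edge black if the entries to its left sum to $0$, and a vertical edge black if the entries above it sum to $1$. This is the usual six-vertex encoding. It identifies
\begin{equation}\label{Eq:ASM}
\text{ASMs of size $n$}\quad\text{with}\quad\text{cone configurations in which all arcs are black.}
\end{equation}

A \emph{DPP} of order $n$ is a filling of a shifted Young diagram, possibly empty, by integers from $\{1,\dots,n\}$ that decrease weakly along rows and strictly down columns. The first part of each row must exceed the length of that row and must not exceed the length of the previous row.

Consider a cone configuration without contacts. Let $\lambda_1>\dots>\lambda_t$ be its black arcs, and put $\lambda_0=n$ and $\lambda_{t+1}=0$. Its black edges form vertex-disjoint paths in the grid, the $i$-th of which runs from $(0,\lambda_{i-1}-1)$ to $(\lambda_i,0)$. For each horizontal step of the $i$-th path at height $y$, write a part $y+1$ in row $i$. This is the known bijection between such path families and DPPs~\cite{Lalonde,BDZ}. It identifies
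\begin{equation}\label{Eq:DPP}
\text{DPPs of order $n$}\quad\text{with}\quad\text{cone configurations without contacts.}
\end{equation}
By \eqref{Eq:ASM} and \eqref{Eq:DPP}, every ASM and every DPP has a link pattern.

\subsection{Webs and markings}

A \emph{web} is a finite directed graph embedded in a closed rectangle, considered up to isotopy. Its vertices in the interior are trivalent \emph{sources} and trivalent \emph{sinks}. Its other vertices are univalent and lie on the sides, away from the corners. Circles without vertices are allowed. The \emph{faces} are the components of the complement of the web in the rectangle. A component of the web is \emph{closed} if it does not meet the boundary.

The left and right sides of the rectangle are the \emph{walls}. The web cuts the walls into segments, and each of these segments is called a \emph{root}.

\begin{Def}
A \emph{marking} of a web places a mark in one of the three angles at each source, in such a way that every face contains either exactly one mark and no root, or exactly one root and no mark.
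\end{Def}

Two observations will be used repeatedly.
\begin{enumerate}
\item[(F1)] A face without a root must be marked by a source on its boundary.
\item[(F2)] Both faces along an edge that ends on a wall contain a root. So a source on such an edge must mark the opposite angle, and if a source lies on two such edges there is no marking.
\end{enumerate}
A \emph{corner edge} is an edge from boundary to boundary that cuts off one corner of the rectangle and nothing else. Adding a corner edge creates one face and one root in it, so it does not affect the markings.

\begin{Lemma}\label{Lem:Web}
Let $W$ be a web.
\begin{enumerate}
\item[(i)] If $W$ has a closed component, it has no marking.
\item[(ii)] If a face of $W$ is a digon, replacing the digon and its two adjacent edges by one edge induces a bijection on markings.
\item[(iii)] Suppose that a face of $W$ is a square. Let $W'$ and $W''$ be the two webs obtained by erasing two opposite sides of the square and smoothing out its four vertices. Then the markings of $W$ are in bijection with the disjoint union of the markings of $W'$ and of $W''$.
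\end{enumerate}
In \textup{(ii)} and \textup{(iii)}, the marks of all remaining sources are kept.
\end{Lemma}

\begin{proof}
(i) An innermost closed component with $s\ge0$ sources bounds $s+1$ faces, by Euler's formula. These faces contain no roots and at most $s$ marks.

(ii) The digon is marked by its only source, and the other faces do not change.

(iii) Number the sides of the square cyclically, and let $f_i$ be the face across side~$i$. One of the two sources of the square marks its inside. The other marks an outer angle along some side $i$, and $i$ determines both marks. Let $W'$ arise by erasing sides $1$ and $3$. By symmetry, it suffices to match the markings of $W$ that have $i\in\{1,3\}$ with the markings of $W'$.

If $f_1\ne f_3$, these two faces merge in $W'$. In a marking of $W'$, exactly one of them contains a mark or a root, and $f_i$ has to be the other one. This gives the bijection.

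If $f_1=f_3$, some simple closed curve meets $W$ only in one point of side $1$ and one point of side $3$. Say that it encloses side $2$. Then $W'$ has no marking, by~(i). Suppose that $W$ has one. By (i), the part of $W$ inside the curve is connected. It has $s$ sources, $s$ sinks and $3s-1$ edges for some $s$, so it bounds $s$ faces. These faces take the marks of all $s$ sources. Hence the source on side $2$ marks neither the square nor $f_1$, and $i=2$. Both sets are therefore empty.
\end{proof}

\section{Wieland gyration for marked labellings}\label{Sec:Gyr}

In this section we work on a rectangular grid with legs. A \emph{label} is a pair $(b,w)$ of nonnegative integers, its \emph{black} and \emph{white values}. Its \emph{size} is $b+w$, and will never exceed $2$. Pairs are added and compared componentwise. A black edge has the label $(1,0)$ and a white edge the label $(0,1)$. We put
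\[
T=(3,2).
\]
When the edges are directed, a \emph{half} of a vertex is a pair of consecutive edges at that vertex which are both incoming or both outgoing.

\begin{Def}\label{Def:Frame}
A \emph{frame} gives each edge a direction and a size, such that every vertex can be divided into two halves. It also fixes the label of each leg, and declares each leg to be either \emph{outer}, with label at most $(1,2)$, or \emph{inner}, with label at most $(2,0)$.

A \emph{labelling} of the frame gives each remaining edge a label of the prescribed size, subject to the following \emph{vertex condition}. If the four edges at a vertex are all incoming or all outgoing, their labels sum to $T$. Otherwise the two halves have the same sum, and this sum is at most $T$.
\end{Def}

A labelling determines a web. An edge with $b=1$ carries a strand in its own direction, and an edge with $b=2$ carries a strand in the opposite direction. Separate the halves of each vertex by a short diagonal segment, and complete each half according to its black values:
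\begin{itemize}
\item for $\{1,1\}$, the two strands meet in a trivalent vertex, whose third strand runs to the diagonal;
\item for $\{1,0\}$ or $\{2,0\}$, the strand runs to the diagonal;
\item for $\{2,1\}$, the two strands are joined.
\end{itemize}
By the vertex condition, the two halves fit together with consistent directions. If a vertex can be divided in two ways, its nonzero black values are $2,1$ or $1,1,1$, and both divisions give the same web. For example, a contact becomes a sink and a source joined by an edge. A \emph{marked labelling} is a labelling together with a marking of its web.

A labelling also determines \emph{white curves}, carried by the edges with $w=1$. In a half with white values $\{1,1\}$ the two curves are joined, and in a half with white values $\{1,0\}$ the curve runs to the diagonal. The curves match up the outer legs with $w=1$. We call this matching the \emph{pairing} of the labelling.
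\medskip

A cell is \emph{active} if its two edges at each of its vertices form a half and, in the case of a side or corner cell, one of its legs is inner and the other is outer. The \emph{flip} of an active cell will reverse the direction at each of its edges and replace the sum $s$ of each of its halves by $T-s$. Any such change preserves the vertex condition. It also leaves unchanged the strands and curves that cross the diagonals.

The \emph{dual} of a leg with label $\ell$ is the reversed leg with label $(1,2)-\ell$ if the leg is outer, and $(2,0)-\ell$ if it is inner.

\begin{Def}[Flips]\label{Def:Flip}
\leavevmode
\begin{enumerate}
\item In a \emph{corner cell}, the two legs exchange places and are replaced by their duals.
\item In a \emph{side cell}, one leg is incoming and one is outgoing. They exchange places, keeping their labels $\ell,\ell'$ and remaining incoming and outgoing respectively. The third edge is reversed, and its label $e$ becomes $T-\ell-\ell'-e$.
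\item An \emph{interior cell} is flipped only when its sizes are $2,1,1,1$ in cyclic order. Its edges are reversed and receive the sizes $1,1,2,1$. The black values, read in the same order, change as follows:
\[
\begin{array}{l|l}
\text{one edge} & 2000\to0121,\quad 2101\to0020,\quad 2100\to0021,\quad 2001\to0120\\
\text{two edges} & 2010\to1020\\
\text{one vertex} & 1100\to1021,\quad 1001\to1120,\quad 2110\to0011,\quad 2011\to0110\\
\text{two vertices} & 1110\to1011,\quad 1011\to1110,\quad 1101\to0111,\quad 0111\to1101\\
\text{digon} & 1000\to1121,\quad 2111\to0010\\
\text{square} & 1010\to1111,\quad 0101\to1111,\quad 1111\to1010\text{ or }0101 .
\end{array}
\]
In the last case the marking decides, by Lemma~\ref{Lem:Web}(iii).
\end{enumerate}
\end{Def}

The way in which markings are carried along is part of the next proof.

\begin{Prop}\label{Prop:Flip}
The flip of an active cell is a bijection between the marked labellings of the old frame and those of the new frame, and it preserves the pairing, in each of the following cases:
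\begin{enumerate}
\item[(a)] an interior cell with sizes $2,1,1,1$;
\item[(b)] a side cell whose legs have black values at most $1$, except that on the top side the inner leg may have black value $2$;
\item[(c)] a corner cell such that, in whichever of the two frames its legs are incoming, the inner leg lies on the wall and has size at most $1$.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) The half sums are at most $T$ precisely when the two halves that contain the edge of size $2$ have a positive black sum. This allows $18$ words before the flip and $18$ after it, and the table lists all of them. In each entry, the black sums of corresponding halves add up to $3$ and their sizes add up to $5$. So the half sums are replaced by their complements in $T$.

In the first four rows of the table, the two webs are the same; the first column describes the part that lies in the cell. In the fifth row they differ by a digon. In the last row, $1111$ is a square and $1010$, $0101$ are its two smoothings. Lemma~\ref{Lem:Web} now gives the bijection.

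If at most two white curves cross the diagonals of the cell, they are joined to each other before and after the flip. Four cross them only for $1101\to0111$ and $2010\to1020$. Here the white values are $1010$ and $0101$ respectively, both before and after the flip.

(b) The inner leg has white value $0$, so the new white value of the third edge is nonnegative. At most two curve ends are involved, so the pairing is preserved. Let $b$ and $b'$ be the old and the new black value of the third edge. The rule is its own inverse. It thus suffices to show that there is no marking if $b'<0$, and to match the markings otherwise.

If one leg has black value $0$, then $b'\ge0$. The web is unchanged, except that the end of a strand may slide along the side.

Suppose that both legs have black value $1$, so that $b'=1-b$. If $b=2$, an edge of the web joins the two legs. On a horizontal side, the face that it cuts off violates (F1). On a wall, the face on its other side has two roots. So there is no marking. If $b\le1$, one of the two webs has two separate edges running to the boundary. The other has in addition a rung between them, with a source at one end and a sink at the other. On a horizontal side, this source must mark the small face between the rung and the side, and all other faces correspond. On a wall, the small face takes over the root of the face behind the rung, and by (F2) the source marks the latter face. In both cases the markings correspond bijectively.

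Finally, suppose that the legs have black values $2$ and $1$ and lie on the top side, so that $b'=-b$. If $b=0$, the web is unchanged. If $b=1$, the strands of the two legs meet in a sink, and the face between them violates (F1).

(c) The half sum is complemented because $(1,2)+(2,0)=T$, and the white curves do not change. Record the black values of the leg on the wall and of the leg on the horizontal side, in this order. With the incoming legs written on the left, the possibilities are
\[
(1,0)\leftrightarrow(1,1),\qquad (1,1)\leftrightarrow(0,1),\qquad (0,0)\leftrightarrow(1,2),\qquad (0,1)\leftrightarrow(0,2).
\]
In the first case a source appears, together with a small face at the corner. This face takes over the root of the face that contained the corner before, and by (F2) the new source marks the latter face. In the second case a sink disappears, together with a small face at the corner and its root. In the third case a corner edge appears, and in the fourth the web is unchanged. Each time the markings correspond bijectively.
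\end{proof}

\begin{Def}[Gyration]
Let $p\in\{1,2\}$, and let the grid have at least two rows and two columns. In a frame of \emph{type $p$}, all edges point to the right or downwards, the top and right legs are outer, and the left and bottom legs are inner. The leftmost top leg and the lowest right leg have size $p$. The topmost left leg and the rightmost bottom leg have size $2-p$. All other edges have size $1$.

\emph{Gyration} flips every cell of such a frame $F$ once, including the side and corner cells. The cells are taken row by row from the top, and from left to right in each row. The resulting frame is denoted by $F'$.
\end{Def}

To describe $F'$, we name three vertices $P,Q,S$, two edges $v,h$ and two cells $f,g$ at the lower right corner of the grid:
\begin{equation}\label{Eq:Corner}
\begin{array}{ccccc}
 & & & P & \longrightarrow\\
 & & f & \phantom{\scriptstyle v}\big\downarrow{\scriptstyle v} & \\
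 & Q & \overset{h}{\longrightarrow} & S & \longrightarrow\\
 g & \big\downarrow & & \big\downarrow &
\end{array}
\end{equation}

\begin{Thm}\label{Thm:Gyr}
Let $F$ be a frame of type $p$. Gyration is a bijection from the marked labellings of $F$ to those of $F'$, and it preserves the pairing. All edges of $F'$ point to the right or downwards, and the following holds.
\begin{enumerate}
\item The top legs have moved one step to the left and the right legs one step up. The dual of the topmost right leg is now the rightmost top leg, and the dual of the leftmost top leg is now the right leg at $S$.
\item The left and bottom legs are inner. Those at $Q$ and $S$ have sizes $2-p$ and $p$, and the others have size $1$.
\item The edges $v$ and $h$ have sizes $3-p$ and $p$. The other edges between two vertices have size $2$ if they are vertical edges of the last column, and size $1$ otherwise.
\end{enumerate}
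\end{Thm}

\begin{proof}
When a cell is reached, its top and left edges have been reversed once, and its bottom and right edges not at all. So its edges form halves. In the end every direction has been reversed twice.

The first flip sets two legs in motion. An inner leg travels along the top side with size $p$, then down the right side with size $2-p$, and ends at the bottom of $S$. An outer leg travels down the left side with size $3-p$, then along the bottom with size $p$, and ends to the right of $S$. The last corner cell contains these two legs. Every other side or corner cell after the first contains one of them and a leg of the opposite kind, which is pushed back by one place. So all cells are active, conditions (b) and (c) of Proposition~\ref{Prop:Flip} hold, and (1) and (2) follow.

The side flips give the horizontal edges of the first row the size $3-p$, and the vertical edges of the first column the size $p$. An interior flip exchanges the sizes of opposite edges. By induction, each interior cell is therefore reached with sizes $3-p$ on top, $p$ on the left, and $1$ on its other two edges. This is condition (a).

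Finally, suppose that a travelling leg passes a leg of size $\sigma$. On the right side, the edge between them receives the size $5-(2-p)-\sigma-p=3-\sigma$. On the bottom side, it receives the size $5-p-\sigma-(3-p)=2-\sigma$. This proves (3).
\end{proof}

We can now state the main results.

\begin{Thm}\label{Thm:Main}
There is an explicit bijection $\Phi$ from ASMs of size $n$ to DPPs of order $n$ with the following properties.
\begin{enumerate}
\item $\Phi(A)$ has the same link pattern as $A$.
\item If the $1$ in the top row of $A$ is in column $i$, then $\Phi(A)$ has exactly $i-1$ parts equal to $n$.
\item $\Phi$ consists of $O(n^3)$ flips and $O(n)$ further steps. Both $\Phi$ and $\Phi^{-1}$ can be computed in polynomial time.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{Thm:FPL}
There is an explicit bijection from FPLs of size $n$ to DPPs of order $n$ that preserves the link pattern and can be computed in polynomial time in both directions. In particular, exactly $A_\pi$ DPPs of order $n$ have link pattern $\pi$.
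\end{Thm}

\section{From FPLs to descending plane partitions}\label{Sec:Proof}

The case $n=1$ is trivial, so let $n\ge2$. In an ASM all arcs are black and contacts are allowed, whereas in a DPP the arcs may have either colour and contacts are forbidden. We release the arcs one at a time while confining the contacts to a shrinking rectangle.

\subsection{Intermediate configurations}

For $1\le a\le n-1$, let $R_a$ be the subgrid with vertices $(x,y)$, $0\le x\le a$, $0\le y\le a-1$. The edges that leave it are its legs. In particular, each of the arcs $1,\dots,a$ gives one left leg and one bottom leg.

\begin{Def}
An element of $\cH_a$ is a cone configuration in which the arcs $1,\dots,a$ are black and all contacts lie in $R_a$, together with a marking of the web that its black edges form in $R_a$.
\end{Def}

\begin{Lemma}\label{Lem:Top}
Forgetting the marking is a bijection from $\cH_{n-1}$ to the ASMs of size~$n$.
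\end{Lemma}

\begin{proof}
An ASM has no contact in its top row, so we must show that its web in $R_{n-1}$ has exactly one marking. The black edges in $R_{n-1}$ form $n$ noncrossing paths that touch at the contacts. One of them starts on the top side, the others start on the left wall, and all of them end on the bottom side.

The faces of the web are the two regions beyond the extreme paths, and the pieces into which the contacts cut the regions between consecutive paths. The two extreme regions, and the first piece between any two consecutive paths, contain one root each. Every other piece has no root and begins at the lower right angle of a source. All other sources on its boundary have a larger value of $x-y$. By (F1) and downward induction on $x-y$, every source must mark its lower right angle, and this choice is a marking.
\end{proof}

\begin{Lemma}\label{Lem:Bottom}
There is a bijection from $\cH_1$ to the DPPs of order $n$ that preserves the link pattern and changes no colours except those of arc $1$ and of the edge from $(0,0)$ to $(1,0)$.
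\end{Lemma}

\begin{proof}
Let $\xi,\xi'$ be the black values of the top legs of $R_1$, from left to right, and let $\eta$ be that of its right leg. In any cone configuration $\xi+\xi'=1+\eta$. So $(\xi,\xi',\eta)$ is $(0,1,0)$, $(1,0,0)$ or $(1,1,1)$. For each triple there is one colouring of the two edges in which arc $1$ is black, and one colouring without contacts.

For $(0,1,0)$ these colourings coincide, and the web has no source and one root in each face. For the other two triples, both edges are black in the first colouring and white in the second. For $(1,0,0)$, the only source marks the face between the bottom legs. For $(1,1,1)$, the right source marks that face by (F2), and the left source marks the face between the top legs. In each case there is exactly one marking. At most two of the three legs are white, so the recolouring does not alter the link pattern.
\end{proof}

\subsection{Releasing one arc}

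Let $2\le a\le n-1$. Fix the colours of the top and right legs of $R_a$ and of all edges outside $R_a$, with no contact outside $R_a$. In this subsection, $\cH_a$ and $\cH_{a-1}$ stand for the subsets with these colours. Let $\xi$ and $\eta$ be the black values of the leftmost top leg and of the lowest right leg of $R_a$.

By definition, $\cH_a$ is the set of marked labellings of a frame $F$ of type $1$ on $R_a$.

In $\cH_{a-1}$, the black value $\zeta$ of arc $a$ may vary. Neither end of this arc is a contact, so $\zeta$ is \emph{admissible}: either $\zeta=0$, or $\zeta=1$ and $\xi=\eta=0$. For admissible $\zeta$ we define a frame $F_\zeta$ of type $2$ on $R_a$. It arises from $F$ by adding the label $(\zeta,1-\zeta)$ of the arc to the leftmost top leg and to the lowest right leg, and giving the label $(0,0)$ to the two legs that formed the arc. Every element of $\cH_{a-1}$ then yields a labelling of some $F_\zeta$.

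\begin{Lemma}\label{Lem:Type2}
The set $\cH_{a-1}$ is in bijection with the disjoint union, over admissible $\zeta$, of the sets of marked labellings of $F_\zeta$.
\end{Lemma}

\begin{proof}
Consider a marked labelling of $F_\zeta$. At the upper left and the lower right vertex, the halves have black sum at most $1$.

Suppose that the first row contains a contact, and take the leftmost one. Its two incoming strands come from the top side without passing a vertex of the web. The face between them violates (F1). Suppose next that the last column contains a contact, and take the lowest one. Its two outgoing strands reach the right wall without passing a vertex of the web, which contradicts (F2).

So all contacts lie in $R_{a-1}$. For any labelling with this property, the web in $R_a$ arises from the web in $R_{a-1}$ by prolonging its top and right ends to the top and right sides, and possibly adding a corner edge through the upper right vertex. The two webs therefore have the same markings.
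\end{proof}

By Theorem~\ref{Thm:Gyr}, the frames $F'$ and $F'_\zeta$ differ only in the six edges shown in~\eqref{Eq:Corner}. The sizes of $v$ and $h$ and the black values of the four legs are as follows:
\[
\begin{array}{c|cc|cccc}
 & v & h & \text{right of }P & \text{right of }S & \text{below }Q & \text{below }S\\ \hline
F' & 2 & 1 & \eta & 1-\xi & 1 & 1\\
F'_\zeta & 1 & 2 & \eta+\zeta & 1-\xi-\zeta & 0 & 2
\end{array}
\]
From now on $v$ and $h$ also denote the black values of these edges. The vertex condition at $S$ says that $v+h=2-\xi$ in $F'$, and that $v+h=3-\xi-\zeta$ in $F'_\zeta$.

\begin{Prop}\label{Prop:Corner}
The following rule, which keeps all other labels, gives a bijection from the marked labellings of $F'$ to the disjoint union, over admissible $\zeta$, of the sets of marked labellings of $F'_\zeta$.
\[
\begin{array}{c|cc|l|cc}
 & \xi & \eta & (v,h)\text{ in }F' & \zeta & (v,h)\text{ in }F'_\zeta\\ \hline
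1 & 1 & \text{any} & (1,0) & 0 & (1,1)\\
2 & 0 & 0 & (2,0) & 1 & (1,1)\\
3 & 1 & \text{any} & (0,1) & 0 & (0,2)\\
4 & 0 & 0 & (1,1),\text{ the source at $Q$ marks $f$} & 1 & (0,2)\\
5 & 0 & \text{any} & (1,1),\text{ the source at $Q$ marks $g$} & 0 & (1,2)
\end{array}
\]
\end{Prop}

\begin{proof}
In each row, the outgoing halves at $P$ and $Q$ have the same sums in both frames. So the rule respects the vertex condition in both directions. The right-hand side lists every possibility for $\zeta$ and $(v,h)$ exactly once. On the left, the only labels that are missing are $\xi=0$, $\eta=1$, $(v,h)=(2,0)$. In that case the source at $S$ has two edges that end on the wall, so there is no marking. It remains to compare markings.

In rows 1 and 2, the second web arises from the first by merging the last two strands on the bottom side into a sink, which is then joined to the bottom side. Faces, roots and sources are unaffected.

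In row 3, the first web has a source at $Q$ with two edges to the bottom side. It must mark the face between them. In the second web this source and this face are replaced by a single edge.

In rows 4 and 5, the first web has sources at $S$ and $Q$. By (F2), the source at $S$ marks the face between the legs below $Q$ and $S$. So the source at $Q$ marks its angle in $f$ or its angle in $g$. If $\eta=1$, there is also a source at $P$, which marks $f$ by (F2). Hence these two rows cover all markings. The face at the corner of the rectangle contains just its root and plays no role.

In the second web of row 4, the strand at $P$ runs to the wall and the strand at $Q$ runs to the bottom side. The face of $f$ thus contains a root in place of its mark, and the other faces are unaffected.

In the second web of row 5, the strands on $v$ and $h$ are joined, and the two legs at $S$ carry a corner edge. Let $d$ be the face of the first web to the right of $v$; it contains a root. The face of $g$ loses its mark and is merged with $d$. If these two faces are distinct, this is a bijection on markings. If they coincide, the first web has no marking in which $g$ is marked. The second web then has no marking either, since the strand on $v$ and $h$ belongs to a closed component.
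\end{proof}

\begin{Prop}\label{Prop:Step}
Gyration of $F$, followed by the rule of Proposition~\ref{Prop:Corner} and by the inverse of gyration of $F_\zeta$, is a bijection $\cH_a\to\cH_{a-1}$ that preserves the link pattern.
\end{Prop}

\begin{proof}
The map is bijective by Theorem~\ref{Thm:Gyr}, Proposition~\ref{Prop:Corner} and Lemma~\ref{Lem:Type2}. The white curves in $R_a$ and on arc $a$ connect the white top and right legs of $R_a$ in pairs. It suffices to show that these connections are preserved.

In $\cH_a$, the connections are the pairing of the labelling. In $\cH_{a-1}$, they are obtained from the pairing by attaching arc $a$, with the two halves at its ends, to the two outer legs of size $2$. Gyration preserves the pairing, and it moves the leftmost top leg to $S$ and the lowest right leg to $P$. So we only have to compare the curves on the six edges of~\eqref{Eq:Corner}, with the arc attached in the case of $F'_\zeta$.

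These two systems of curves have the same ends. The possible ends are the diagonals at $P$ and $Q$, the leftmost top leg if $\xi=0$, and the lowest right leg if $\eta=0$. With at most two ends there is nothing to prove. Four ends occur only in row 2 of the table. There the arc is black, and in both frames $v$ has white value $0$ and $h$ has white value $1$. So both systems join $Q$ to the leftmost top leg and $P$ to the lowest right leg.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Let $\Phi$ be the composition
\[
\{\text{ASMs}\}\longrightarrow\cH_{n-1}\longrightarrow\cH_{n-2}\longrightarrow\dots\longrightarrow\cH_1\longrightarrow\{\text{DPPs}\}
\]
of the bijections of Lemma~\ref{Lem:Top}, Proposition~\ref{Prop:Step} and Lemma~\ref{Lem:Bottom}. Each of them preserves the link pattern.

None of them changes the top row of $G_n$. In an ASM whose top $1$ is in column $i$, the black path makes $i-1$ horizontal steps in that row. In a DPP, these steps are the parts equal to $n$.

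Each gyration consists of $O(n^2)$ flips. A flip, or any of the other steps, requires at most an inspection of the faces of a web with $O(n^2)$ edges.
\end{proof}

For $n=3$, the bijection is given in the following table. The link patterns are written as parenthesis words.
\[
\begin{array}{c|ccccccc}
A & \sm{1&0&0\\0&0&1\\0&1&0} & \sm{1&0&0\\0&1&0\\0&0&1} & \sm{0&1&0\\0&0&1\\1&0&0} & \sm{0&1&0\\1&0&0\\0&0&1} & \sm{0&1&0\\1&-1&1\\0&1&0} & \sm{0&0&1\\1&0&0\\0&1&0} & \sm{0&0&1\\0&1&0\\1&0&0}\\[3mm]
\Phi(A) & \emptyset & 2 & 3 & 3\,1 & 3\,2 & 3\,3 & \sm{3&3\\ &2}\\[2mm]
\pi & ()(()) & ()()() & (()()) & (())() & (()()) & ()()() & ((()))
\end{array}
\]

\subsection{The link pattern of an FPL}

It remains to compare the link pattern of an ASM, as defined in Section~\ref{Sec:Def}, with that of an FPL. Wieland's original rule suffices for this.

\begin{proof}[Proof of Theorem~\ref{Thm:FPL}]
We use frames on $G_n$ with $T=(2,2)$ in place of $(3,2)$, with all sizes equal to $1$, and without markings. Inner legs are black, outer legs are white, and a leg has the same colour as its dual. Side and corner cells are flipped as in Definition~\ref{Def:Flip}. To flip an active interior cell, reverse its edges and exchange the two colours on them, unless its white edges are exactly two opposite ones; in that case keep the colours. Each flip is an involution and replaces every half sum $s$ by $T-s$. It preserves the pairing, because four curve ends occur only when the colours are kept.

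The ASMs are the labellings of the frame in which all edges point to the right or downwards, the top and right legs are white, and the other legs are black. Give the cell in row $i$ and column $j$, counted from the upper left with $0\le i,j\le n$, the \emph{level} $i+j$. Repeatedly flip a cell of minimal level and raise its level by $2$, until only the levels $2n-1$ and $2n$ remain. This takes $O(n^3)$ flips. Throughout, the following holds:
\begin{itemize}
\item the levels of adjacent cells differ by $1$;
\item an edge has its original direction if and only if the smaller of the two adjacent levels lies above it or to its left;
\item the leg at a given place has the original colour of that place if and only if it has the original direction.
\end{itemize}
Indeed, these properties imply that a cell of minimal level is active, and its flip maintains them.

At the end the two levels form a chessboard pattern. So at each vertex the four edges are all incoming or all outgoing, and the vertex condition says that two of them are white. The legs alternate in colour, and the topmost left leg is white. The labellings of the final frame are thus exactly the FPLs.

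The white legs have kept their cyclic order, and their final places do not depend on the labelling. We obtain a bijection from ASMs to FPLs that preserves the link pattern up to a fixed rotation. A power of Wieland gyration removes this rotation. Composing the inverse of the resulting map with $\Phi$ proves the theorem.
\end{proof}

\section{Applications}\label{Sec:App}

\subsection{The Razumov--Stroganov correspondence for DPPs}

For $i$ modulo $2n$, let $e_i$ be the map on link patterns that pairs $i$ with $i+1$ and pairs their former partners with each other. It fixes the patterns in which $i$ and $i+1$ are already paired. Extend $e_i$ linearly. Cantini and Sportiello~\cite{CS} proved that $\Psi=\sum_\pi A_\pi\,\pi$ satisfies $\sum_i e_i\Psi=2n\Psi$. Together with Wieland's theorem, Theorem~\ref{Thm:FPL} gives the following.

\begin{Cor}
With $D$ ranging over the DPPs of order $n$, we have
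\[
\sum_{i=1}^{2n}\sum_D e_i\,\pi(D)=2n\sum_D\pi(D).
\]
Moreover, there is an explicit permutation of the DPPs of order $n$ that rotates the link pattern by one step.
\end{Cor}

In other words, the link pattern of a uniformly random DPP has the stationary law of the Markov chain that applies a uniformly chosen $e_i$ at each step.

\subsection{Configurations on the honeycomb lattice}

Split each vertex of the graph underlying the cone configurations into its incoming and its outgoing half, and join the two by a short edge. The result is a piece of the honeycomb lattice on a cone. In a DPP, the black edges and the short edges of the all-white vertices form a perfect matching; compare the lozenge tilings in~\cite{Kratt}. The remaining edges form a fully packed loop configuration on this lattice, whose paths are our white curves.

By Theorem~\ref{Thm:FPL}, every number $A_\pi$ therefore counts honeycomb configurations in one fixed region. In this sense the reduction to stable configurations proposed in~\cite{BFN} has an exact analogue for the FPLs of the square.

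\subsection{Refined enumeration and beyond}

Theorem~\ref{Thm:Main} restricts to bijections $\mathrm{ASM}_{n,i}\to\mathrm{DPP}_{n,i}$, without the auxiliary factors of~\cite{FK}. It also shows that these two sets remain equinumerous when the link pattern is prescribed.

The map $\Phi$ does not transport all the statistics of~\cite{MRR}. For instance, the identity matrix of size $3$ has no inversions, whereas its image has one part. We also do not know a direct description of the permutation of DPPs that rotates the link pattern.

\end{document}
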